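\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbb G}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}

\begin{document}

\title{Relative Brauer groups of genus 1 curves over finite extensions}
\author{Claude}
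\date{Autonomous unpublished manuscript}

\begin{abstract}
Ciperiani and Krashen showed that a genus $1$ curve without rational points splits a nonzero Brauer class once the ground field is replaced by the function field of its Jacobian. We show that a finite extension suffices over every finitely generated field of characteristic $0$ other than a number field, and that the relative Brauer group becomes infinite over an algebraic extension. Over such a field, a genus $1$ curve has a rational point exactly when its elementary obstruction vanishes. To prove this we show that these fields are Brauertsch, which Krashen, Lieblich and Shin had shown in transcendence degree at least $3$. The main tool is a specialization theorem which controls the local images of Mordell--Weil groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective curve of genus $1$ over a field $K$, with Jacobian $E$. The relative Brauer group $\Br(X/K)=\ker(\Br(K)\to\Br(X))$ vanishes if $X$ has a rational point. Ciperiani and Krashen proved a converse after extension of scalars: if $X(K)=\emptyset$, then $\Br(X_L/L)\ne0$ for $L=K(E)$ \cite[Theorem 4.9]{CK}. By iterating, they obtained an extension of infinite transcendence degree over which the relative Brauer group is infinite \cite[Theorem 4.12]{CK}. Here we determine when these transcendental extensions can be avoided, for all finitely generated fields of characteristic $0$.

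\begin{thm*}[\ref{main}]
Let $K$ be finitely generated over $\bQ$, and let $X/K$ be a genus $1$ curve of period $n>1$.
\begin{enumerate}
\item If $K$ is not a number field, then for every $r$ there is a finite extension $L/K$ such that $\Br(X_L/L)$ contains $\Br(X/K)\oplus(\bZ/n)^r$. There is also an algebraic extension $L/K$ such that $\Br(X_L/L)$ is infinite.
\item If $K$ is a number field, then $\Br(X_L/L)\neq0$ for some finite extension $L/K$ if and only if $X(K_v)=\emptyset$ for some place $v$.
\end{enumerate}
\end{thm*}

The class found in \cite{CK} is the value of an element of $\Br(E)$ at the generic point, so the problem is one of specialization. Fein, Saltman and Schacher \cite{FSS} studied such questions for Brauer classes over rational function fields. For arbitrary curves, Krashen, Lieblich and Shin introduced Brauertsch fields (Definition~\ref{brauertsch def}). They proved, by a Lefschetz theorem, that finitely generated fields of transcendence degree at least $3$ over a perfect field are Brauertsch \cite{KLS}. This gives part (1) for those fields. We obtain the exact range in characteristic $0$.

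\begin{thm*}[\ref{brauertsch}]
A finitely generated field of characteristic $0$ is Brauertsch if and only if it is not a number field.
\end{thm*}

The essential case is transcendence degree $1$, for instance $K=\bQ(t)$. Given a nonzero Brauer class on a surface over a number field, one must find a curve on which it survives. No Lefschetz theorem applies, and the class may be everywhere locally trivial on every curve. We do not treat positive characteristic.

Section~\ref{points} contains two constructions of points and curves with prescribed local behavior. In section~\ref{specialization} we use them to find fibers of an abelian scheme whose rational points cannot be distinguished, at finitely many places, from values of sections (Theorem~\ref{sieve}). For an earlier comparison of sections with points of closed fibers, see Sa\"idi and Tamagawa \cite{ST}. Section~\ref{applications} derives the two theorems above, and removes the field extension from the result of \cite{CK} on the elementary obstruction (Corollary~\ref{ob}).

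The proof of Theorem~\ref{sieve} uses the Tate conjecture for divisors on surfaces over number fields. Having no reference to quote for this, we prove it in Appendix~\ref{tate section}, starting from a theorem of Qin \cite{Qin}. The appendix is independent of the rest of the paper.

\subsection{Definitions and notation}

Throughout, $k$ is a number field, $G$ is its absolute Galois group, and $\ov V=V_{\ov k}$. Integrality of local points refers to fixed models, whose choice affects only finitely many places.

\begin{defn}[\cite{KLS}]\label{brauertsch def}
A field $K$ of characteristic $0$ is \emph{Brauertsch} if, for every smooth connected curve $Y/K$ and every finite subgroup of $\Br(Y)$, there are infinitely many closed points $y\in Y$ such that the subgroup injects into $\Br(K(y))$.
\end{defn}

For an abelian variety $A$ over a field $F$, we write $[P]\in H^1(F,A[m])$ for the boundary of $P\in A(F)$, and call such classes \emph{Kummer}. Over a local field, the Kummer classes of $A$ and of its dual $A^\vee$ are exact annihilators. In the case of good reduction and residue characteristic prime to $m$, they are the unramified classes \cite[Chapter I, \S3]{Mi}.

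Sets of places denoted by $S$ are finite and contain no complex places.

\begin{defn}
Let $B/k$ be a smooth curve and $b_0\in B(k)$. An \emph{approximation of $b_0$ at $S$} is a point $b\in B(F)$, with $F/k$ finite, together with places $w_v\mid v$ for $v\in S$, such that $F_{w_v}=k_v$ and $b$ is close to $b_0$ at $w_v$.
\end{defn}

When we assert that an approximation exists, we mean that it can be taken arbitrarily close. The fibers of a finite \'etale cover at nearby local points are canonically isomorphic. We use this to identify their cohomology groups, compatibly with the evaluation of any given finite set of classes on $B$.

\section{Points and curves with prescribed local behavior}\label{points}

Let $Y/k$ be a smooth affine geometrically connected curve, whose smooth completion has genus $g_Y$ and reduced boundary $\partial$. For divisors on $Y$, write $z\sim z'$ if $z-z'$ is the divisor of a function congruent to $1$ modulo $2\partial$. The classes of degree $0$ are the points of a generalized Jacobian $J_Y$. For large $N$, the map from $\operatorname{Sym}^NY$ to the variety of classes of degree $N$ is an affine bundle. The fiber through $z$ is the affine space
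\[|z|=1+H^0(\mc O(z-2\partial)),\]
where $f$ corresponds to $z+\operatorname{div}f$. These spaces are used to construct integral points in \cite{MB}.

\begin{Lem}\label{linear}
Let $z$ be an effective divisor on $Y$ of large degree.
\begin{enumerate}
\item For each finite place $v$, let $\Omega_v\subset|z|(k_v)$ be open and nonempty. Suppose that for almost all $v$ it contains every member supported on integral points. Then some closed point of $Y$ belongs to $|z|(k)$ and to every $\Omega_v$.
\item Suppose $z=y+NH$, where $y\in Y(k)$, the divisor $H>0$ has no real points, and $N$ is large. Then in (1) we may require that at each real place the closed point has exactly one real point, and that this is close to $y$.
\item Let $v$ be finite and let $z'+\sum e_iP_i\in|z|(k_v)$, where $z'\geq0$, $e_i\ge1$, and the $P_i$ are distinct closed points not in $z'$. Suppose $\deg(z-2\partial-\sum P_i)>2g_Y-2$. Then in some arbitrarily close member of $|z|(k_v)$, each $e_iP_i$ is replaced by a single point, totally ramified of degree $e_i$ over $k_v(P_i)$.
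\end{enumerate}
\end{Lem}

\begin{proof}
The universal divisor over $|z|$ is an affine bundle over $Y$, hence geometrically irreducible. By Ekedahl's form of Hilbert irreducibility \cite{Ek}, irreducibility of a member can be ensured by congruence conditions at finitely many arbitrarily large primes. The functions giving a point as in (1) therefore include a coset of a full lattice in $|z|(k\otimes\bR)$.

For (2), it remains to show that the real conditions hold on arbitrarily large balls. Let $f_0$ be the sum of the squares of a basis of $H^0(\mc O(N'H-\partial))$, where $2N'\le N$ and this system has no base points. Consider $f=1+Rf_0+f_1$, with $f_1$ in a given bounded set and $R\to+\infty$. On the real locus, away from $y$, we have $|f_1|\le Cf_0$, and so $f>0$. Near $y$, the section $f/R$ of $\mc O(z)$ tends to $f_0$, which has a simple zero at $y$.

For (3), let $f$ define the given member. Near $P_i$, choose a parameter $s$ and trivialize $\mc O(z)$ so that $f=s^{e_i}$. By Riemann--Roch there is $f_1\in H^0(\mc O(z-2\partial))$ whose value at each $P_i$ is a uniformizer $\varpi_i$. If $\epsilon$ is a small $(\prod e_i)$-th power, the zeros of $f-\epsilon f_1$ near $P_i$ form a point with residue field $k_v(P_i)(\varpi_i^{1/e_i})$.
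\end{proof}

Now let $W/k$ be smooth, affine and geometrically integral, of dimension $d\geq2$. Let $y\in W(k)$ and let $\Sigma$ be a finite set of primes. For $\fp\in\Sigma$, choose a flat affine $\mc O_\fp$-model of $W$ to which $y$ extends as a section of the smooth locus. Let $U_\fp\subset W(\ov{k}_\fp)$ be the set of points with the same reduction as $y$.

\begin{Lem}\label{disc}
Let $H\subset W\setminus\{y\}$ be a finite set of closed points, with exactly one geometric point $y_\fp$ in each $U_\fp$. Then there is a smooth affine geometrically connected curve $Y\subset W$, containing $y$ and $H$, such that
\[\lim_{a\to\infty}p^a(y-y_\fp)=0\quad\text{in }J_Y(k_\fp)\]
for each $\fp\in\Sigma$, where $p$ is the residue characteristic.
\end{Lem}

\begin{proof}
By uniqueness, $y_\fp$ is rational over $k_\fp$. Choose \'etale coordinates $s_1,\dots,s_d$ on the model, centered at $y$. After an $\mc O_\fp$-linear change, $s_2,\dots,s_d$ vanish at $y_\fp$. Multiply these by a function which is a unit at the reduction of $y$ and vanishes on the rest of $H_{k_\fp}$.

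Approximate the resulting functions, for all $\fp\in\Sigma$ at once, by $d-1$ general functions over $k$ of high degree vanishing on $y$ and $H$. By Bertini's theorem they cut out a smooth geometrically connected curve $Y$. Its model is smooth at the reduction of $y$, so $y$ and $y_\fp$ both factor through a map $\Spec\mc O_\fp[[s]][1/p]\to Y$.

For $e$ prime to $p$, every $J_Y[e]$-torsor on this disc comes from $k_\fp$. Hence $y-y_\fp$ is divisible by all such $e$ in $J_Y(k_\fp)$. The quotient of $J_Y(k_\fp)$ by the open subgroup $\{x:p^ax\to0\}$ is finitely generated, since this subgroup contains the unipotent part and the points of a semiabelian variety form a compactly generated group. The image of $y-y_\fp$ in this quotient therefore has $p$-power order, which proves the claim.
\end{proof}

\section{Specializing Mordell--Weil groups}\label{specialization}

In this section $B\subset\bA^1_k$ is a dense open set with coordinate $t$, $A\to B$ is an abelian scheme of relative dimension $g$, $b_0\in B(k)$, and $n\ge2$.

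\begin{thm}\label{sieve}
Let $X_1,\dots,X_r$ be $A$-torsors and let $S$ be a finite set of places. Then $b_0$ has an approximation $b\in B(F)$ at $S$ with the following property. For every $i$ and every $P\in X_{i,b}(F)$, there is a section $Q\in X_i(B)$ such that
\[P-Q(b)\in nA_b(F_{w_v})\qquad\text{for all }v\in S.\]
\end{thm}

We may assume $g>0$. We first prove a version in which sections are replaced by cohomology classes. Fix $c\in B(k)\setminus\{b_0\}$ and put $B^\circ=B\setminus\{c\}$. Fix a finite set $S_0$ containing the real places and those dividing $n$, outside which $A$ has good reduction on the residue disc of $b_0$.

\begin{Prop}\label{cohomological}
Let $m>1$ be a power of $n$, let $S$ be a finite set of places, and let $k'/k$ be a finite Galois extension. Then $b_0$ has an approximation $b\in B^\circ(F)$ at $S$ such that:
\begin{enumerate}
\item for each finite $v\in S$ and each $w\mid v$ other than $w_v$, the field $F_w$ contains $k'$;
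\item for each $P\in A_b(F)$ there is $\xi\in H^1(B^\circ,A[m])$ such that $\xi(b_0)$ is unramified outside $S_0$ and $\xi(b_0)_v=[P]_{w_v}$ for all $v\in S$.
\end{enumerate}
\end{Prop}

The constraints on $P$ will come from reciprocity with classes in $H^1(F,A_b^\vee[m^2])$. We construct these classes first on a rational fiber, where they have unwanted ramification. We then cancel that ramification against classes on other fibers.

\subsection{Classes with one exceptional place}

Enlarge $k'$ so that it differs from $k$, is totally imaginary, and splits $\mu_{m^2}$ and $A^\vee_{b_0}[m^2]$.

\begin{Lem}\label{one place}
There are a connected finite \'etale Galois cover $B^\sharp\to B^\circ$ splitting $A[m]$, with group $\Gamma$, and an element $\sigma\in\Gamma$ acting trivially on $A[m]$, such that the following holds for almost all primes $\fp$.

Let $x\in B^\circ(k_\fp)$ be an integral point whose Frobenius is conjugate to $\sigma$. Then there are a finite extension $F'/k'$, a point $Z\in B^\circ(F')$, and a place $w\mid\fp$ with $F'_w=k_\fp$ at which $Z$ is arbitrarily close to $x$, such that every element of the image of
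\[H^1(k_\fp,A_x^\vee[m])\longrightarrow H^1(k_\fp,A_x^\vee[m^2])\]
is the localization at $w$ of a class in $H^1(F',A_Z^\vee[m^2])$ which is Kummer at all other places.
\end{Lem}

\begin{proof}
Let $B'\to B^\circ_{k'}$ be a component of the scheme of isomorphisms $\mu_{m^2}^{2g}\cong A^\vee[m^2]$ containing a $k'$-point $b'$ above $b_0$. It is geometrically connected over $k'$. Put $f=(t-c)/(b_0-c)$, and put $z=(1+mN)b'$ with $N$ large. Choose a finite set $S_1$ of primes of $k'$, containing those dividing $m$, outside which $B'$, $b'$, $A$, $J_{B'}$ and the affine bundle in degree $N$ have good reduction and $f$ is a unit.

Let $k''/k'$ be a ray class field such that each prime of $k'$ outside $S_1$ splitting in $k''$ has a generator which is an $m$-th power at every place of $S_1$. Let $B''\to B'$ be the pullback of multiplication by $m$ on $J_{B'}$ along $y\mapsto y-b'$. Take $B^\sharp$ to dominate $B''_{k''}$ and the cover given by $f^{1/m^2}$. Let $\sigma$ be the $m$-th power of a generator of an inertia group at $c$.

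The ramification indices of $B''_{k''}$ above $c$ divide $m$, so $\sigma$ acts trivially on its fibers. Thus $x$ lifts to a $k_\fp$-point of $B''_{k''}$. This gives a prime $\mathfrak P=(\varpi)$ of $k'$ with completion $k_\fp$, where $\varpi$ is an $m$-th power at $S_1$. It also gives a lift $x'\in B'(k_\fp)$ such that $x'-b'$ is $m$ times an integral point of $J_{B'}$. Hence
\[z\sim x'+mD\]
over $k_\fp$, where $D$ is effective, integral and of degree $N$. We may take $D$ reduced and disjoint from $x'$.

Lemma~\ref{linear}, parts (1) and (3), gives a closed point $Z\in|z|(k')$ which is close to $z$ at $S_1$ and integral at all other primes. Above $\mathfrak P$, it has one place $w$ of degree one, close to $x'$, and its other places have ramification index divisible by $m$. Let $F'$ be its residue field.

The elements $\varpi^m$ and $f(Z)$ are $m^2$-th powers at the places above $S_1$. At all remaining finite places except $w$, their valuations are divisible by $m^2$. Under the identification $A_Z^\vee[m^2]=\mu_{m^2}^{2g}$, any tuple of monomials in these two elements is therefore Kummer away from $w$. At $w$, the element $\varpi$ is a uniformizer. The unit $f(Z)$ has order $m$ modulo $m^2$-th powers there, because $\sigma$ multiplies $f^{1/m^2}$ by a primitive $m$-th root of unity. So $\varpi^m$ and $f(Z)$ generate $k_\fp^{*m}/k_\fp^{*m^2}$, which is the image of $H^1(k_\fp,\mu_m)$ in $H^1(k_\fp,\mu_{m^2})$.
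\end{proof}

\subsection{Cancelling ramification}

The use of a Hilbert-generic fiber below, to show that a class extends over $B^\circ$, follows an idea of Wiesend \cite{Wie}.

\begin{proof}[Proof of Proposition~\ref{cohomological}]
Take $B^\sharp$, $\Gamma$ and $\sigma$ from Lemma~\ref{one place}. Enlarge $S$ to contain $S_0$ and the places ramified in the fiber of $B^\sharp$ at $b_0$. Let
\[\mc L\subset\prod_{v\in S}H^1(k_v,A_{b_0}[m])\]
be the image of $H^1(\Gamma,A[m])$ under evaluation at $b_0$. For (2), it suffices to arrange that $([P]_{w_v})_v\in\mc L$ for all $P$. Indeed, the resulting $\xi(b_0)$ is unramified outside $S$, and at $v\in S\setminus S_0$ it equals the unramified class $[P]_{w_v}$.

\emph{Step 1: classes on a rational fiber.}
By Hilbert irreducibility, choose $b_1\in B^\circ(k)$, close to $b_0$ at $S$, such that the associated map $G\to\Gamma$ is surjective. The classes in $H^1(k,A_{b_1}[m])$ which are Kummer outside $S$ form a finite group. If such a class $h$ is not inflated from $\Gamma$, it restricts to a nonzero homomorphism on $\ker(G\to\Gamma)$. It is then nonzero on some element above $\sigma$, and such elements act trivially on $A_{b_1}[m]$.

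By Chebotarev's theorem there is thus a nonempty finite set $\Sigma$ of large primes, with Frobenius conjugate to $\sigma$, such that every $h$ in this finite group which vanishes on $\Sigma$ is inflated from $\Gamma$. The localization of such an $h$ at $S$ lies in $\mc L$. Poitou--Tate duality \cite[Theorem 1.7.3]{Ru} now shows that every element of $\mc L^\perp$ is the localization of a class in $H^1(k,A^\vee_{b_1}[m])$ which is Kummer outside $S\cup\Sigma$.

Choose such classes for generators $\gamma_1,\dots,\gamma_s$ of $\mc L^\perp$, with $s\geq1$, and push them into $A^\vee[m^2]$. Together they form a class
\[\gamma\in H^1(k,M_{b_1}),\qquad M=A^\vee[m^2]^s.\]
For $\fp\in\Sigma$, Lemma~\ref{one place} gives a point $Z_\fp$, close to $b_1$ at a place $w_\fp$, and a class in the cohomology of $M_{Z_\fp}$ which agrees with $\gamma$ at $w_\fp$ and is Kummer elsewhere.

\emph{Step 2: a curve carrying all these classes.}
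Embed $M$ in a torus $R$ over $B^\circ$ which is a Weil restriction of a split torus, and put $W=R/M$. This is a smooth affine geometrically integral $k$-variety with an $M$-torsor $R\to W$. By Hilbert's Theorem~90, for any field $F$ and $b\in B^\circ(F)$ we have
\[W_b(F)/R_b(F)=H^1(F,M_b).\]
Lift $(b_1,\gamma)$ to $y\in W(k)$, and choose the sets $U_\fp$ of Lemma~\ref{disc}.

Take $Z_\fp$ sufficiently close to $b_1$ at $w_\fp$. By weak approximation on the fiber of $R$, we may then lift $Z_\fp$ and its class to a point of $W$ which lies in $U_\fp\setminus\{y\}$ at $w_\fp$. Since local orbits of $R$ are unbounded, we may also keep this lift outside the sets $U_{\fp'}$ at all other places above $\Sigma$. Exactly one embedding into $\ov k_\fp$ then sends the lift into $U_\fp$, so the lift generates the field over which $Z_\fp$ was defined.

Let $H$ be the sum of the resulting closed points. Their residue fields contain $k'$. Let $Y\subset W$ be the curve given by Lemma~\ref{disc}.

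Call a closed point of $Y_{k_v}$ \emph{good} if the class of the $M$-torsor there is Kummer, and call a divisor good if all its points are. By Krasner's lemma, a point close to a given one has a residue field containing that of the given one. The implicit function theorem, applied to the associated $(A^\vee)^s$-torsor, then shows that goodness is an open condition on effective divisors. For almost all $v$, integral points are good. The divisor $H$ is good everywhere except at the points $y_\fp$, and $y$ is good outside $S\cup\Sigma$.

\emph{Step 3: the cancellation.}
Put $z=y+(N-1)H$, where $N$ is a large multiple of $m^2$. We claim that $|z|(k_\fp)$ has a good member for each $\fp\in\Sigma$.

Write $H=y_\fp+H'$ over $k_\fp$, so that $H'$ is good and nonzero. For large $N_1$, the map to divisor classes is smooth at $N_1H'$. So there is an open subgroup $\Omega\subset J_Y(k_\fp)$ such that each class in $N_1H'+\Omega$ contains a good effective divisor close to $N_1H'$. Since $\fp\nmid m$, Lemma~\ref{disc} gives a positive multiple $u$ of $m^2$ with $(1-u)(y-y_\fp)\in\Omega$. For $N>u+N_1$ we obtain
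\[z\sim uy+(N-u)y_\fp+z',\]
with $z'$ effective, good, and disjoint from $y$ and $y_\fp$. By Lemma~\ref{linear}(3), we may replace the first two terms by nearby points whose ramification indices are divisible by $m^2$. At these points $A$ has good reduction and $M$ is a power of $\mu_{m^2}$. The class of the torsor comes from $k_\fp$, so it has become unramified. These points are therefore good, proving the claim.

Lemma~\ref{linear}, parts (1) and (2), now gives a closed point $\Spec F\to Y$ in $|z|(k)$ which is good outside $S$. At finite $v\in S$ it is close to $z$, and at real $v$ it has a single real point, close to $y$. Let $b$ be its image in $B^\circ(F)$, and let $w_v$ be the place close to $y$. The other places above a finite $v\in S$ are close to $H$, which gives (1).

The $M$-torsor provides $s$ classes in $H^1(F,A_b^\vee[m^2])$. They are Kummer away from the $w_v$, and at the $w_v$ they are the images of $\gamma_1,\dots,\gamma_s$. For $P\in A_b(F)$, global reciprocity therefore gives
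\[\sum_{v\in S}\langle[P]_{w_v},\gamma_{j,v}\rangle_v=0\qquad(1\le j\le s).\]
Thus $([P]_{w_v})_v\in\mc L^{\perp\perp}=\mc L$.
\end{proof}

\subsection{From classes to sections}

We need two results of Serre \cite{Se} on an abelian variety $A'/k$. First, $H^1(G_\ell,V_\ell A')=0$, where $G_\ell$ is the image of $G$ in $\operatorname{GL}(V_\ell A')$. Second, every subgroup of finite index in $A'(k)$ contains the kernel of $A'(k)\to\prod_{v\in S}A'(k_v)/e$ for some $S$ and $e$.

\begin{proof}[Proof of Theorem~\ref{sieve}]
Suppose first that the only torsor is $A$ itself. By the Lang--N\'eron theorem and Poincar\'e reducibility, there is a constant isogeny factor $q:A\to A'\times B$ which identifies the invariants of $\pi_1(\ov{B^\circ})$ in $V_\ell A$ with $V_\ell A'$.

For a power $m$ of $n$ and a finite set $S'\supset S$, let $\Xi(m,S')$ be the set of pairs
\[(\xi,Q')\in H^1(B^\circ,A[m])\times A'(k)/m\]
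such that $\xi(b_0)$ is unramified outside $S_0$, and $q\xi(b_0)=[Q']$ at each place in $S'\setminus S_0$. These sets are finite, because $H^1(\ov{B^\circ},A[m])$ is finite and only finitely many values of $\xi(b_0)$ are allowed. They form an inverse system.

Let $(\xi,Q')$ belong to the limit, and take its $\ell$-component for some $\ell\mid n$. The class $q\xi(b_0)-[Q']$ vanishes at almost all places. By Chebotarev's theorem it is inflated from $G_\ell$, so it is zero in $H^1(k,V_\ell A')$. By Corollary~\ref{sections}, there is $Q\in A(B)\otimes\bQ_\ell$ such that $\xi-[Q]$ is geometrically trivial. This difference lies in the subspace $H^1(k,V_\ell A')$, where it is given by
\[q\xi(b_0)-[qQ(b_0)]\in A'(k)\otimes\bQ_\ell.\]
So $\xi$ comes rationally from $A(B)\otimes\bQ_\ell$. The cokernel of $A(B)\otimes\bZ_\ell\to H^1(B^\circ,T_\ell A)$ is the torsion-free group $T_\ell H^1(B^\circ,A)$. Therefore $\xi$ comes from $A(B)\otimes\bZ_\ell$.

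By compactness, for some $m$ and $S'$ the image of $\Xi(m,S')$ in $\prod_{v\in S}H^1(k_v,A_{b_0}[n])$ is contained in that of $A(B)$. Apply Proposition~\ref{cohomological} to $m$ and $S'$, taking $k'$ to have ramification indices divisible by $m$ at $S'\setminus S_0$. Given $P\in A_b(F)$, take $\xi$ as in that proposition and put $Q'=\operatorname{Tr}_{F/k}(qP)$.

For $v\in S'\setminus S_0$ and a place $w\mid v$ other than $w_v$, the local trace of $qP$ is divisible by $m$, as one sees on reducing modulo $v$. Hence $(\xi,Q')\in\Xi(m,S')$. So for some $Q\in A(B)$ we have $[P]_{w_v}=[Q(b_0)]_v$ modulo $n$ at all $v\in S$. Since $A(B)/n$ is finite and $b$ is close to $b_0$, we may replace $Q(b_0)$ by $Q(b)$. This settles the first case.

In general, we must also arrange that the nontrivial $X_i$ have no points above $b$. Embed $A$ in its Weil restriction $A_1$ from a finite \'etale cover splitting all the $X_i$, and let $\pi:A_1\to A_2=A_1/A$ be the quotient. Then $X_i=\pi^{-1}(s_i)$ for some $s_i\in A_2(B)$, and $s_i\notin\pi A_1(B)$ if $X_i$ is nontrivial.

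By N\'eron's specialization theorem, after moving $b_0$ slightly at $S$ we may assume that $A_2(B)\to A_{2,b_0}(k)$ is injective. By Serre's second result, after enlarging $S$ and replacing $n$ by a multiple, each such $s_i$ remains outside the image of $A_1(B)$ in $\prod_{v\in S}A_{2,b_0}(k_v)/n$. Now apply the first case to $A\times_BA_1$. A point of $X_{i,b}(F)\subset A_{1,b}(F)$ would contradict this choice.
\end{proof}

\section{Applications}\label{applications}

\subsection{Specializing Brauer classes}

We use Harari's theorem \cite[Th\'eor\`eme 2.1.1]{Ha}: if $V/k$ is smooth, projective and geometrically integral, $U\subset V$ is a dense open set, and $\alpha\in\Br(U)\setminus\Br(V)$, then $\alpha$ takes a nonzero value on $U(k_v)$ for infinitely many $v$.

We also recall \cite[Lemma 3.2, Theorem 3.5]{CK}. For an elliptic curve $E$ over a field $K$ of characteristic $0$, there is a decomposition
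\begin{equation}\label{decomposition}
\Br(E)=\Br(K)\oplus H^1(K,E).
\end{equation}
If $\mc A_X$ corresponds to a torsor $X$, then $\mc A_X(P)\in\Br(X_L/L)$ for all $P\in E(L)$.

\begin{thm}\label{brauertsch}
A finitely generated field $K$ of characteristic $0$ is Brauertsch if and only if it is not a number field.
\end{thm}

\begin{proof}
Suppose $K$ is a number field. Let $Y$ be a conic whose quaternion algebra ramifies at four places, and let $\alpha$ be a quaternion algebra ramified at just two of them. Then $\alpha$ is nonzero in $\Br(Y)$, but is split by every closed point of $Y$.

Now suppose $K$ has positive transcendence degree. Let $Y/K$ be a smooth connected curve and $\mc G\subset\Br(Y)$ a finite subgroup. Since we may shrink $Y$, it suffices to find one closed point at which $\mc G$ injects.

Let $k$ be the algebraic closure of $\bQ$ in $K(Y)$. Choose a smooth projective model $V/k$ of $K(Y)$ which maps to a projective model of $K$. Choose a dense open $U\subset V$ on which $\mc G$ is defined and whose generic fiber lies in $Y$. An integral ample divisor of $V$ dominates the model of $K$. If it meets $U$, its generic point is thus a closed point of $Y$.

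For each class in $\mc G\setminus\Br(V)$, choose a place $v$ and a nonempty open subset of $U(k_v)$ on which it is nonzero. We use distinct finite places for distinct classes. These classes survive on any smooth divisor meeting all of these open sets.

\emph{The case $\dim V\ge3$.}
In a sufficiently ample linear system, the geometric generic member has the same Picard number as $\ov V$. In dimension $3$ this is the Noether--Lefschetz theorem \cite[Theorem 3.33]{Vo}. By \cite[Th\'eor\`eme 5.2]{An}, the same holds for all smooth members over $k$ outside a thin set. Choose such a member $W$ meeting our local open sets.

The Picard varieties of $V$ and $W$ agree, so $\Pic(V)\otimes\bQ/\bZ\to\Pic(W)\otimes\bQ/\bZ$ is surjective. The compactly supported cohomology of the affine variety $\ov V\setminus\ov W$ vanishes in degrees at most $2$. By the Hochschild--Serre spectral sequence, $H^2(V,\bQ/\bZ(1))\to H^2(W,\bQ/\bZ(1))$ is therefore injective. The Kummer sequence shows that $\Br(V)\to\Br(W)$ is injective, as required.

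\emph{The case $\dim V=2$.}
Take a general pencil of hyperplane sections, of degree $n\geq2$. Restrict it to a smooth family $C\to B$, with $B\subset\bA^1_k$, whose fibers all meet $U$. Let $A$ be its relative Jacobian.

For each nonzero $\alpha\in\mc G\cap\Br(V)$, the stack of $\alpha$-twisted line bundles on the fibers is a $\bG_m$-gerbe over a torsor $X$ under $\Pic_{C/B}$. Let $\omega$ be its class. For $b\in B(F)$, the class $\alpha$ vanishes on $C_b$ if and only if $\omega(P)=0$ for some $P\in X_b(F)$. Tensor product gives
\begin{equation}\label{omega}
\omega(P+P')=\omega(P)+\fa_{C_b}(P'),
\end{equation}
where $\fa_{C_b}:\Pic_{C_b/F}(F)\to\Br(C_b/F)$ is the obstruction map, which is killed by $n$.

The $\bZ$-torsor $X/A$ is trivial, so $X$ is a disjoint union of $A$-torsors. By twisting with $\mc O(1)$, we need consider only $n$ of them. For a section $Q$ of one of these, $\omega(Q)\in\Br(B)$ is nonzero, since $\alpha$ is nonzero on $C$. By \eqref{omega} and finiteness of $A(B)/n$, only finitely many classes $\omega(Q)$ occur. Each is either a nonzero constant class or subject to Harari's theorem.

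By weak approximation we can therefore choose $b_0\in B(k)$ and $S$ so that every $\omega(Q)(b_0)$ is nonzero at some place of $S$. We can also arrange that $S$ contains the places chosen earlier and that $C_{b_0}$ meets the corresponding open sets.

Apply Theorem~\ref{sieve} to all these torsors, for all $\alpha$. For each $P$ above the resulting point $b$, there is a section $Q$ such that, by \eqref{omega},
\[\omega(P)_{w_v}=\omega(Q)(b)_{w_v}=\omega(Q)(b_0)_v\qquad(v\in S).\]
So $\omega(P)\ne0$, and $\alpha$ survives on $C_b$. The classes in $\mc G\setminus\Br(V)$ survive because $b$ is close to $b_0$. The image of $C_b$ in $V$ is the required ample divisor.
\end{proof}

\subsection{Relative Brauer groups over algebraic extensions}

\begin{thm}\label{main}
Let $K$ be finitely generated over $\bQ$, and let $X/K$ be a genus $1$ curve of period $n>1$.
\begin{enumerate}
\item If $K$ is not a number field, then for every $r$ there is a finite extension $L/K$ such that $\Br(X_L/L)$ contains $\Br(X/K)\oplus(\bZ/n)^r$. There is also an algebraic extension $L/K$ such that $\Br(X_L/L)$ is infinite.
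\item If $K$ is a number field, then $\Br(X_L/L)\neq0$ for some finite extension $L/K$ if and only if $X(K_v)=\emptyset$ for some place $v$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), the group $\Br(X/K)$ is finite by \cite[Proposition 4.11]{CK}. Apply Theorem~\ref{brauertsch} to the subgroup $\Br(X/K)\oplus\langle\mc A_X\rangle$ of \eqref{decomposition}. We obtain a finite extension $L_1/K$ and an injection
\[\Br(X/K)\oplus\bZ/n\hookrightarrow\Br(X_{L_1}/L_1).\]
Since $\mc A_X$ takes a value of order $n$ over $L_1$, the period of $X_{L_1}$ is still $n$. Iterating gives finite extensions $L_1\subset L_2\subset\cdots$, with injective transition maps on relative Brauer groups. The field $L_r$ proves the first assertion, and $\bigcup_rL_r$ proves the second.

Part (2) is a consequence of classical duality. If $X$ has points everywhere locally, then so does $X_L$, and $\Br(X_L/L)=0$ by the Hasse principle for Brauer groups. If $X(K_v)=\emptyset$, Tate's local duality gives $P\in E(K_v)$ with $\mc A_X(P)\ne0$. We may move $P$ so that it is algebraic over $K$, and take $L=K(P)$.
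\end{proof}

\subsection{The elementary obstruction}

The elementary obstruction of $X$ vanishes when $\ov K^*\to\ov K(X)^*$ has a Galois-equivariant retraction. For genus $1$ curves, this is known to imply the existence of a rational point over $p$-adic fields, and over number fields if the Tate--Shafarevich group is finite \cite{BCS,Wi}. The implication fails over $\bC((t))$ \cite{Wi}.

\begin{cor}\label{ob}
Let $K$ be finitely generated over $\bQ$, of positive transcendence degree. A genus $1$ curve over $K$ has a rational point if and only if its elementary obstruction vanishes.
\end{cor}

\begin{proof}
A rational point gives a retraction \cite[\S1.1]{CK}. Conversely, a retraction remains equivariant over every finite extension $L/K$, so $\Br(L)\to\Br(L(X))$ is injective for all such $L$. By Theorem~\ref{main}, the period of $X$ is $1$.
\end{proof}

\appendix

\section{Galois invariant classes over number fields}\label{tate section}

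\begin{thm}\label{tate}
For a smooth projective surface $V/k$, the space $H^2(\ov V,\bQ_\ell(1))^G$ is spanned by classes of divisors on $V$.
\end{thm}

Only the following consequence was used above.

\begin{cor}\label{sections}
For an abelian scheme $A$ over a dense open $B\subset\bA^1_k$, the map $A(B)\otimes\bQ_\ell\to H^1(\ov B,V_\ell A)^G$ is surjective.
\end{cor}

\begin{proof}
We may shrink $B$, and the assertion passes to isogeny factors. So assume that $A$ is the Jacobian of a smooth proper curve $C\to B$ with a section. Then $H^1(\ov B,V_\ell A)$ is a direct summand of $H^2(\ov C,\bQ_\ell(1))$.

An invariant class has weight $0$, so it comes from a smooth compactification $V$ of $C$. The kernel of restriction is spanned by divisor classes, and $\operatorname{NS}(\ov V)\otimes\bQ_\ell$ is a semisimple direct summand of $H^2(\ov V,\bQ_\ell(1))$. The class therefore has an invariant lift. Apply Theorem~\ref{tate} and restrict the divisors to the generic fiber.
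\end{proof}

The proof of Theorem~\ref{tate} adapts to torsors the transcendence method behind the period theorem of Masser and W\"ustholz \cite{MW}, using a determinant of jets as in the slope method of Bost \cite{Bo}. For Seshadri constants in this setting, see Gaudron and R\'emond \cite{GR}.

A nonalgebraic invariant class will give torsors of growing order which converge to the trivial torsor at a complex place. Their large order makes certain determinants nonzero, while the convergence makes these determinants too small.

\subsection{A sequence of torsors}

Suppose Theorem~\ref{tate} fails. The assertion descends along alterations and finite extensions of $k$. By \cite[Theorem 8.2]{dJ}, we may therefore assume that $V$ is geometrically connected and has a regular flat projective model $\mc V$ over $\mc O_k$.

The group $\Br(\ov V)^G[\ell^\infty]$ is infinite. Qin's theorem \cite[Theorem 1.2]{Qin} states that $\Br(\mc V)\to\Br(\ov V)^G$ has finite cokernel. Since $\Br(\mc V)[\ell]$ is finite, some element of $T_\ell\Br(\mc V)$ has nonzero image in $T_\ell\Br(\ov V)$. Its components are represented by Azumaya algebras, by Gabber's theorem. Lift this element to
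\[\xi\in\varprojlim_j H^2_{\rm fl}(\mc V,\mu_{\ell^j}).\]

We no longer need regularity. Extend $k$ so that it is totally imaginary and some general pencil of hyperplane sections has a rational base point. Fix a complex place $v_0$. Let $C\to B\subset\bP^1$ be the pencil over an affine open set where it is smooth, and let $A$ be its Jacobian, of relative dimension $g$.

After scaling $\xi$ and subtracting a multiple of the hyperplane class, $\xi$ has degree $0$ on the fibers. It then defines a class $\xi\in H^1(B,T_\ell A)$. Since $\Br(V_\bC)$ injects into $\Br(C_{\bC(t)})=H^1(\bC(t),A)$, the torsors $\xi/\ell^j$ have unbounded order over $\bC(t)$.

After shrinking $B$, choose a symmetric rigidified line bundle $L$ on $A$, with sections $x_0,\dots,x_r$ embedding $A$ in $\bP^r\times B$. We may assume that $x_0$ restricts to the rigidification along the zero section. Choose algebraic relative \'etale coordinates $z=(z_1,\dots,z_g)$ centered along the zero section, and let $\omega_i$ be the invariant forms equal to $dz_i$ there.

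Choose the coordinate $t$ so that $0,\infty\in B$. Let $\bP^1\setminus B$ be defined by a polynomial $f$ of degree $a$, and put $u=t^a/f(t)$. Then $u:B\to\bA^1$ is finite and vanishes only at $0$.

At every place, give $L$ its fiberwise canonical metric, for which the theorem of the cube is an isometry. At $v_0$ its curvature is a smooth form $\beta$ on $A(\bC)$, satisfying $[N]^*\beta=N^2\beta$.

The group $\pi_1(B(\bC))$ is free of finite rank. Cocycles with values in $H_1(A_0(\bC),\bR/\bZ)$ thus form a compact torus. Take a convergent subsequence of the cocycles $\xi/\ell^j$, and form differences $\xi/\ell^j-\xi/\ell^{j'}$ with $j\gg j'\to\infty$. We obtain $A$-torsors $X_\nu$ over $B$ such that:
\begin{itemize}
\item $X_\nu$ comes from an integer multiple of $\xi$ in $H^1(B,A[N])$, where $N=N_\nu\to\infty$ is a power of $\ell$;
\item the order of $X_\nu$ over $\bC(t)$ tends to infinity;
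\item its cocycle lifts to a cocycle $c_\nu$ with values in $H_1(A_0(\bC),\bR)$, and $c_\nu\to0$.
\end{itemize}

Write $X=X_\nu$, and let $\pi:X\to A$ be the associated twist of multiplication by $N$. Let $X'$ be the normalization in $X$ of the closure of $A$ in $\bP^r\times\bP^1$. On $X'$ put
\[\theta=N^{-2}\pi^*\mc O_{\bP^r}(1),\qquad\Phi=u^*(\infty).\]
On $X$, the class $\theta=N^{-2}\pi^*L$ inherits metrics from $L$. Let $Y$ be the fiber of $X$ at $0$. Below, constants are independent of $\nu$ unless indicated otherwise.

\subsection{Local charts}

\begin{Lem}\label{charts}
There are constants $0<r_v\le1$ and $C_v\ge0$, with $r_v=1$ and $C_v=0$ for almost all $v$, as follows. Every $y\in Y(\bC_v)$ is the center of a chart on $X$, an open polydisc of radius $r_v$ with coordinates $t,s_1,\dots,s_g$, such that $ds_i=\omega_i$ on $T_yY$. On this chart, $\pi^*L$ has an analytic frame $\lambda$ with
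\[\big|\log\|\lambda\|_v\big|\le C_vN^2.\]
\end{Lem}

\begin{proof}
Let $v$ be finite, with uniformizer $\varpi$. For large $e$, the map from $B$ to the projective Hilbert scheme of $\mc V$ extends over $R=\mc O_v[[t/\varpi^e]]$. We may take $e=0$ for almost all $v$. This gives a flat projective curve $\mc C/R$ mapping to $\mc V$.

Every Azumaya algebra on $\mc C$ is split. Indeed, the closed fiber is a proper curve over a finite field, so it has trivial Brauer group. A splitting lifts to the thickenings because coherent $H^2$ vanishes, and it algebraizes by Grothendieck's existence theorem. Hence $\xi|_{\mc C}\in\varprojlim\Pic(\mc C)/\ell^j$.

The existence theorem also shows that $\Pic(\mc C)$ is an extension of a finitely generated group by a profinite group. So $\xi|_{\mc C}$ is a finite $\bZ_\ell$-linear combination of line bundles. Consequently, on a fixed disc about $0$, the class $\xi$ is a $\bZ_\ell$-linear combination of finitely many fixed analytic sections $P_i$ of $A$. On this disc we may identify $X$ with $A$ so that
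\[\pi=[N]+\sum m_iP_i,\qquad0\le m_i<N.\]
At a complex place the same holds with no $P_i$.

Since $A_0$ is smooth and projective, the implicit function theorem gives charts $\psi$ of uniform radius at all its points, with the stated normalization. By the theorem of the cube, $(N\psi+\sum m_iP_i)^*L$ is isometric to a product of the pullbacks of $L$ by $\psi$, $P_i$, $\psi+P_i$ and $P_i+P_j$, with exponents $O_v(N^2)$. After a uniform shrinking, each of these pullbacks has a frame with uniformly bounded logarithmic norm, namely a normalized coordinate section.

For almost all $v$, the curve $\mc C$ is smooth, the $P_i$ are integral, and the metric comes from the abelian scheme over $R$. The charts and frames then exist integrally on entire residue polydiscs.
\end{proof}

At $v_0$ we have much larger charts.

\begin{Lem}\label{tube}
Let $\kappa>0$. There is $C_1\ge1$ such that, for large $R$, the coordinates $z$ identify a neighborhood in $A(\bC)$ of the zero section over $\{|u|<R\}$ with
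\[U_R=\{|u|<R\}\times\{|z|<R^{-C_1}\}.\]
There are also analytic torsor isomorphisms $X_\nu(\bC)\cong A(\bC)$ such that, for fixed $R$ and large $\nu$, the bundle $\pi^*L$ has a frame $\lambda_\nu$ on $U_R$ satisfying
\[\big|\log\|\lambda_\nu\|\big|\le2\kappa N^2\log R\qquad\text{for }|u|\le R/2,\ |z|\le R^{-C_1}/2.\]
\end{Lem}

\begin{proof}
Let $h_j$ be the metric on $L$ obtained by pulling back the Fubini--Study metric by $[2^j]$ and taking the $4^j$-th root. The ratio $h_1/h_0$ is positive, continuous and semialgebraic, and $u$ is proper on $A(\bC)$. By \L ojasiewicz's inequality, $|\log(h_1/h_0)|\le C\log(2+|u|)$. Telescoping gives, for the canonical metric $h$,
\begin{equation}\label{metric}
|\log(h/h_j)|\le2C4^{-j}\log(2+|u|).
\end{equation}

Fix $j$ with $2C4^{-j}\le\kappa/4$. Over each $b$, consider the radii on which $z$ has an inverse and $\|x_0\|_{h_j}$ stays within a factor $2$ of its value at $z=0$. This condition is semialgebraic and holds locally uniformly for small radii. So it holds for the radius $(2+|u(b)|)^{-C'}$, for some $C'$. For suitable $C_1$ and large $R$, we obtain the chart $U_R$ and the bound $|\log\|x_0\||\le\kappa\log R$ on it.

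Since $B(\bC)$ is Stein, $H^1(B(\bC),\Lie A)=0$. Thus $c_\nu$ is the coboundary of a holomorphic section $\sigma_\nu$ of $\Lie A$ over the universal cover. Choosing it linearly in the cocycle, we have $\sigma_\nu\to0$ locally uniformly. This identifies $X(\bC)$ with $A(\bC)$, so that $\pi(P)=N(P+\exp\sigma_\nu)$. The curvature of $\theta$ is locally the translate of $\beta$ by $\exp\sigma_\nu$, and hence tends to $\beta$ in $C^\infty$.

The manifold $U_R$ is Stein and has the homotopy type of a finite graph. So $\pi^*L$ has a frame $\lambda$ there, and the functions
\[\psi_\nu=N^{-2}\log\|\lambda\|-\log\|x_0\|\]
satisfy $dd^c\psi_\nu\to0$. On $U_R$, the operator $dd^c$ maps smooth real functions onto closed real $(1,1)$-forms. By the open mapping theorem, $\psi_\nu=\psi_\nu'+\psi_\nu''$ with $\psi'_\nu\to0$ and $\psi''_\nu$ pluriharmonic.

The periods of the conjugate of a pluriharmonic function lie in $H^1(U_R,\bR)$, and all periods occur. Reducing them modulo the integral lattice, we write $N^2\psi''_\nu$ as $\log|f_\nu|$ plus a member of a fixed compact family, with $f_\nu$ a holomorphic unit. For $\lambda_\nu=\lambda/f_\nu$ we then have $N^{-2}\log\|\lambda_\nu\|\to\log\|x_0\|$ locally uniformly.
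\end{proof}

\subsection{Separating jets}

\begin{Lem}\label{jets}
For each integer $\tau\geq1$ there is an integer $M$ as follows. For large $\nu$, every $y\in Y(\ov k)$, and all sufficiently large multiples $d$ of $N^2$, the sections of $d(M\theta+\Phi)$ on $X'$ generate the jets modulo $\fm_y^{\tau d}$.
\end{Lem}

\begin{proof}
We work over $\bC$. Extend the $t$-adic valuation to $\Omega=\ov{\bC(t)}$, and let $o$ be the origin of $A_0$. For $P\in A(\Omega)$, let $\mu_o(P)\in[0,1]$ be the valuation of the ideal $P^*\fm_o$ if $P$ specializes to $o$, and $0$ otherwise. Let $\ov\mu(P)$ be its average over the conjugates of $P$. Let $\hat h$ be the canonical height over $\bC(t)$.

We claim that for every $\delta>0$ there is $\eta>0$ such that
\[\Sigma=\{P:\hat h(P)<\eta,\ \ov\mu(P)\ge\delta\}\]
is finite. Otherwise there are distinct $P_i$ with $\hat h(P_i)\to0$ and $\ov\mu(P_i)\ge\delta$. Pass to a subsequence which is generic in an irreducible subvariety $Z\subset A$. Then $Z$ contains $o$ and has dimension $e+1\ge2$.

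On the closure of the graph of $[s]$ on $Z$, the nef $\bQ$-divisor $s^{-2}([s]^*\mc O(1)+\Phi)$ has self-intersection at least $s^{-2}$. Counting conditions shows that some multiple of it, say by $j$, has a nonzero section of $\fm_o$-adic order at least
\[cjs^{-2/(e+1)}\ge cj/s,\]
where $c>0$ depends only on $Z$. Intersecting with the curves defined by the $P_i$ gives $\hat h(P_i)+Cs^{-2}\ge c\delta/s$ for large $i$. This is impossible for large $s$, proving the claim.

Take $\delta=1/(8\tau^2)$, and choose $M\ge2\tau$ with $8\tau/M<\eta$. Suppose an irreducible curve $D\subset X'$ has multiplicity $\mu$ at $y$ and
\[(M\theta+\Phi)\cdot D<2\tau\mu.\]
It does not lie in $Y$, where $\theta$ is numerically a very ample class. Let $m$ be its degree over $\bP^1$, and let $y_1,\dots,y_m\in X(\Omega)$ be its generic points. Then $\mu\le m<2\tau\mu$ and $\theta\cdot D/m<2\tau/M$. For large $\nu$ it follows that
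\[\hat h(y_i-y_j)\le4N^{-2}\hat h(\pi y_1)\le8\tau/M+CN^{-2}<\eta.\]

Define $\mu_y$ on $X(\Omega)$ in the same way as $\mu_o$. Then $\mu=\sum_i\mu_y(y_i)$ and $\mu_o(y_i-y_j)\ge\mu_y(y_i)\mu_y(y_j)$. Grouping the pairs into Galois orbits gives
\[2\delta m^2<\mu^2\le\sum_{i,j}\ov\mu(y_i-y_j)\le\delta m^2+|\Sigma|m.\]
So $m<|\Sigma|/\delta$. But the order of $X$ over $\bC(t)$ divides $m$, a contradiction for large $\nu$.

The Seshadri constant of the ample class $M\theta+\Phi$ at $y$ is therefore at least $2\tau$. By \cite[Theorem 5.1.17]{La}, this constant is the asymptotic order of jets separated by the multiples of the class.
\end{proof}

\subsection{The determinant}

\begin{proof}[Proof of Theorem~\ref{tate}]
Take $\tau=20a$, then $M$ from Lemma~\ref{jets}, and then $C_1$ from Lemma~\ref{tube} with $\kappa=1/M$.

The map $(x,u):X'\to\bP^r\times\bP^1$ is finite. So the sections of $d(M\theta+\Phi)$ are spanned by products of monomials in $x$ and $u$ with elements of a finite set, which depends on $\nu$ but not on $d$. The monomials have degree at most $Md/N^2$ in $x$ and at most $d$ in $u$. We regard these products as sections of $Md\theta$ on $X$.

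Let $D=\binom{\tau d+g}{g+1}$, the dimension of $\mc O_{X,y}/\fm_y^{\tau d}$, and put $q=MdD$. The forms $dt,\omega_1,\dots,\omega_g$ trivialize the determinant of this space along $Y$. Taking the determinant of the jets of any $D$ of our products therefore gives
\[\Delta\in H^0(Y,q\theta).\]
By Lemma~\ref{jets}, for each $y\in Y(\ov k)$ and large $d$, some such $\Delta$ is nonzero at $y$. Lemma~\ref{charts} and Cauchy's inequalities give
\begin{equation}\label{all places}
q^{-1}\log\|\Delta\|_v\le C'_v+o(1)\qquad(d\to\infty).
\end{equation}
Here the $C'_v$ are independent of $\nu$ and almost all zero. The error term may depend on $\nu$, and vanishes outside a finite set of places independent of $d$.

At $v_0$, identify $Y(\bC)$ with $A_0(\bC)$ by Lemma~\ref{tube}. We claim that there are $c>0$ and $C$, independent of $R$, such that for large $R$, then large $\nu$, and then large $d$,
\begin{equation}\label{gain}
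q^{-1}\log\|\Delta(y)\|_{v_0}\le C-c\log R\qquad\text{if }|z(y)|\le R^{-C_1}/4.
\end{equation}

We may suppose $\Delta(y)\ne0$. Filter the jets by the ideals $t^j\fm_y^i+\fm_y^{i+j+1}$, ordered first by $i+j$ and then by $j$. The graded piece indexed by $(i,j)$ is $t^j\operatorname{Sym}^i(T_y^*Y)$, tensored with the fiber of $Md\theta$, and does not depend on a chart. After a unitary change, our $D$ sections are adapted to this filtration. By Hadamard's inequality, $\|\Delta(y)\|$ is at most the product of the norms of their leading terms. By Lemma~\ref{charts}, each of these norms is at most $e^{Cd}$.

Consider one of these sections whose leading term has $j\ge\tau d/2$ and $i\le d/C_1$. By \eqref{metric}, its norm over $|u|<R$ is at most $R^{2d}$. In the frame of Lemma~\ref{tube}, it is thus a function bounded by $R^{4d}$ on the compact set specified there.

Expand this function in $z-z(y)$, and let $\psi$ be a coefficient of degree $i$. It is holomorphic on $|u|\le R/2$ and bounded there by $C^iR^{5d}$. It vanishes to order at least $j$ at $t=0$. The maximum principle, applied to $\psi^a/u^j$, bounds its coefficient of $t^j$ by
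\[e^{Cd}R^{5d-j/a}\le e^{Cd}R^{-5d}.\]
The frame has norm at most $R^{2d}$, so the leading term has norm at most $e^{Cd}R^{-3d}$. The proportion of our $D$ sections with such $(i,j)$ is bounded below in terms of $g$, $\tau$ and $C_1$ alone. This proves \eqref{gain}.

Fix a smooth function $\chi:A_0(\bC)\to[0,1]$, supported in a small coordinate ball and equal to $1$ near the origin. For small $\rho>0$, put
\[\varphi_\rho=\epsilon\chi\log(|z|^2+\rho^2)\le0.\]
Let $\beta_0=\beta|_{A_0}$, which is also the curvature of $\theta$ on $Y$. For a sufficiently small $\epsilon>0$, independent of $\rho$, the form $\beta_0+dd^c\varphi_\rho$ is positive. Apply \eqref{gain} to finitely many values $R=2^j$, and use \eqref{all places} away from the origin. After decreasing $\epsilon$ in terms of $c$ and $C_1$, we get
\[q^{-1}\log\|\Delta\|_{v_0}\le\varphi_\rho+C\]
for $\nu\ge\nu(\rho)$ and large $d$, with $C$ independent of $\rho$.

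Let $\theta_\rho$ be $\theta|_Y$ with its metric at $v_0$ multiplied by $e^{-\varphi_\rho}$. This adelic metric is semipositive. Compute the height of any $y\in Y(\ov k)$ using sections $\Delta$ with $\Delta(y)\neq0$, and let $d\to\infty$. We find
\[h_{\theta_\rho}(y)\ge-C,\]
with $C$ independent of $y$, $\rho$ and $\nu\geq\nu(\rho)$.

Zhang's inequality \cite[Theorem 1.10]{Zh} says that the normalized height of a projective variety, for an ample bundle with semipositive adelic metric, is at least the infimum of the heights of its algebraic points. The degree $\theta^g\cdot Y=L^g\cdot A_0$ is fixed. Hence the arithmetic self-intersection $\theta_\rho^{g+1}$ is bounded below independently of $\rho$.

On the other hand, the canonical metric has arithmetic self-intersection $0$. So, up to a fixed positive factor,
\[\theta_\rho^{g+1}=\sum_{j=0}^g\int_{A_0(\bC)}\varphi_\rho\,\beta_0^j\wedge(\beta_0+dd^c\varphi_\rho)^{g-j}
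\le\int_{|z|\le\rho}\varphi_\rho\,(dd^c\varphi_\rho)^g.\]
By scaling, $(dd^c\varphi_\rho)^g$ has positive mass on $|z|\le\rho$, independent of $\rho$. The right side therefore tends to $-\infty$ as $\rho\to0$. This contradiction proves the theorem.
\end{proof}

\end{document}
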